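# Logarithmic Weisfeiler–Leman identifies all graphs with an excluded minor

Claude

*Autonomous unpublished manuscript*

## 1. The problem and the result

Levet, Rombach and Sieger identify graphs of bounded rank-width in $O(\log n)$ Weisfeiler–Leman (WL) rounds. Their key idea is to follow a decomposition of logarithmic height that is neither canonical nor ever computed. Its cuts may be large, provided boundedly many pebbles describe each one. We apply this idea to graphs with an excluded minor.

**Previous results.**

- Isomorphism of $K_h$-minor-free graphs is in polynomial time (Ponomarenko). It is solvable in time $n^{\mathrm{polylog}\,h}$ (Grohe–Neuen–Wiebking) and is fixed-parameter tractable (Lokshtanov–Pilipczuk–Pilipczuk–Saurabh).
- These graphs have bounded WL dimension (Grohe, JACM 2012 and his 2017 monograph). This gives only a polynomial bound on the number of rounds.
- Constant dimension and $O(\log n)$ rounds suffice for bounded treewidth (Grohe–Verbitsky 2006), 3-connected planar graphs (Verbitsky 2007) and planar graphs (Grohe–Kiefer 2021). The last paper left bounded genus and excluded minors open.
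- Isomorphism is in logspace for planar graphs (Datta–Limaye–Nimbhorkar–Thierauf–Wagner), $K_5$- or $K_{3,3}$-minor-free graphs (Datta–Nimbhorkar–Thierauf–Wagner), bounded genus (Elberfeld–Kawarabayashi) and bounded treewidth (Elberfeld–Schweitzer).

To my knowledge, no NC isomorphism test was known for a general excluded minor, and no bound on the WL dimension polynomial in $h$. All citations are from memory.

**Theorem 1.** For every $h$ there is $k=h^{O(1)}$ with the following property. Every vertex-coloured $K_h$-minor-free graph $G$ on $n\ge2$ vertices is distinguished from every graph $H\not\cong G$ by a sentence of $k$-variable counting logic of quantifier depth $O(k\log n)$. Hence $k$-WL identifies $G$ in $O(k\log n)$ rounds.

Each WL round is in logspace-uniform $\mathsf{TC}^0$ (Grohe–Verbitsky), which gives:

**Corollary 2.** For every proper minor-closed class, graph isomorphism is in logspace-uniform $\mathsf{TC}^1\subseteq\mathsf{NC}^2$.

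For fixed $h$ the round bound is optimal, since distinguishing one cycle from two cycles of half the length takes $\Omega(\log n)$ rounds.

**Method.** Our separators are unions of boundedly many *patches*. A patch may be huge, but a bounded tuple defines each of its vertices. Patches are merged over $O(\log n)$ stages, each costing constant quantifier depth. A local version of Whitney's uniqueness theorem keeps the defining tuples from growing. The proof does not use Grohe's theorem.

## 2. Conventions and cited tools

We may assume $|V(H)|=n$. For a vertex set $U$, let $N(U)$ be its set of neighbours outside $U$, and let $N[U]=U\cup N(U)$.

A bijection $\varphi:V(G)\to V(H)$ is **exact on $R$** if, for every $v\in R$, it preserves the colour of $v$ and $N(\varphi(v))=\varphi(N(v))$. If $R$ is connected, then $\varphi(R)$ is a component of $H-\varphi(N(R))$.

For tuples of length at most $k$, write $z\equiv_d z'$ if they satisfy the same $k$-variable counting formulas of depth at most $d$ in their respective graphs. This equivalence passes to subtuples and to smaller $d$, and $\equiv_0$ means partial isomorphism. We use Hella's extension property:

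**(E)** If $|z|<k$ and $z\equiv_{d+1}z'$, there is a bijection $f$ with $zv\equiv_d z'f(v)$ for all $v$.

Besides the standard facts on treewidth, balanced separators and brambles, we use the following.

**(T1) Local structure theorem** (Robertson–Seymour, Graph Minors XVI; see also Diestel–Kawarabayashi–Müller–Wollan). For every $h$ there are $\alpha,\theta_0\ge1$ as follows. Let $G$ be $K_h$-minor-free with a tangle of order at least $\theta_0$. Then there are a set $A$ of at most $\alpha$ vertices and an edge-disjoint decomposition $G-A=G_0\cup G_1\cup\dots\cup G_m$ with these properties, where $\Omega_i=V(G_i\cap G_0)$ for $i\geq1$.

- Distinct $G_i$ meet only in $G_0$.
- $G_0$ is drawn in a surface of Euler genus at most $\alpha$. There are discs with disjoint interiors, the $i$-th meeting the drawing exactly in $\Omega_i$, on its boundary.
- Each $G_i$, $i\ge1$, is a *cell*, meaning $|\Omega_i|\le3$, or one of at most $\alpha$ pairwise disjoint *vortices*.
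- A vortex has a path decomposition $(V_\omega)_{\omega\in\Omega_i}$, in boundary order, with $\omega\in V_\omega$ and adhesion at most $\alpha$. Let $Z^\circ_\omega$ consist of $\omega$ and the vertices that $V_\omega$ shares with other bags. Then $|Z_\omega^\circ|\le\kappa:=2\alpha+1$.
- Every cell interior $V(G_i)\setminus\Omega_i$ and every set $V_\omega\setminus Z_\omega^\circ$ lies on the small side of the separation given by its neighbourhood.

By Gorsky–Seweryn–Wiederrecht (2025), $\alpha$ and $\theta_0$ can be taken polynomial in $h$. We use their result only for the estimate $k=h^{O(1)}$.

**(T2)** A graph of Euler genus at most $\alpha$ and treewidth $w$ has a grid minor of side $\Omega(w/\alpha)$ (Demaine–Fomin–Hajiaghayi–Thilikos).

**(T3)** Consider disjoint circles in a surface, and a component of their complement whose closure meets them all. If no circle bounds a disc disjoint from that component, their number is at most the Euler genus (Diestel, *Graph Theory*, Appendix B).

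**(T4)** Euler genus is additive over blocks (Stahl–Beineke).

**(T5)** In a plane subdivision of a 3-connected graph, the face boundaries are exactly the induced non-separating cycles (Tutte).

## 3. From decompositions to formulas

A **host** of $G$ is a graph $M$, whose vertices we call *nodes*, with bags $B_x\subseteq V(G)$. Every edge of $G$ must lie in a bag, and each $M_v=\{x:v\in B_x\}$ must be nonempty and connected. For a node set $D$, put
$$B(D)=\bigcup_{x\in D}B_x,\qquad R(D)=\{v:M_v\subseteq D\}.$$
Then $N(R(D))\subseteq B(N(D))$.

Our hosts come with a partition of their nodes into **sheets**. A **patching** partitions the nodes into connected *patches*, each inside one sheet. Contracting the patches gives its quotient $Q$. We apply $B$ and $R$ to a set of patches by taking its union.

Fix positive integers $b,c$. A node set $P$ is **rigid in $D$** if there are a tuple $p$ of at most $b$ vertices, and a connected set $R_0\subseteq R(D)$ containing an entry of $p$, such that:

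> every permutation of $V(G)$ that is exact on $R_0$ and fixes $p$ also fixes $B(P)$ pointwise.

The host is **good** if its bags have size at most $b$ and the following holds for every patching and all $X,D\subseteq V(Q)$. Either
$$\operatorname{tw}(Q[N[D]])\le c\sqrt{1+|D\cap X|+|N(D)|},\tag{1}$$
or the union of the patches in $D\setminus X$ contains a connected node set $D_0$, which contains two adjacent patches of one sheet whose union is rigid in $D_0$.

Theorem 1 follows from the next two propositions.

**Proposition 3.** If $G$ has a good host with $m$ nodes, then $G$ is identified with $k=O(b^2c^2)$ variables and quantifier depth $O(k\log 2m)$.

**Proposition 4.** Every $K_h$-minor-free graph has a good host with $O(n^3)$ nodes, where $b$ and $c$ are polynomial in $\alpha$ and $\theta_0$.

The rest of this section proves Proposition 3.

### 3.1 Division

The following is a variant of the division arguments of Frederickson and of Fomin–Lokshtanov–Raman–Saurabh. Put $\gamma=4000c^2$.

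**Lemma 5.** Suppose (1) holds for a given $X$ and all $D$. Let $X\cap D\subseteq Y\subseteq D$ and $\mu=|Y|+|N(D)|$. Then there is $Z\subseteq D$ with $|Z|\le\mu/2$ such that every component $D'$ of $Q[D\setminus Z]$ satisfies $|D'\cap Y|+|N(D')|\le\gamma$.

*Proof.* If $\mu\le\gamma$, take $Z=\emptyset$. We show inductively that, for real $a\ge\gamma/3$, every instance with $\mu\le a$ has a solution of size at most $a/2-16c\sqrt a$. This bound is nonnegative, which settles $a\le\gamma$.

Let $a>\gamma$ and $s=3c\sqrt a$. By (1), at most $s$ vertices separate $Q[N[D]]$ into two sides, each containing at most two thirds of $Y\cup N(D)$. Intersect the sides with $D$. This gives two instances with parameters at most
$$a_1=\lambda a+s,\qquad a_2=(1-\lambda)a+s$$
for some $\lambda\in[1/3,2/3]$. We have $a_i\le5a/6$ and $\sqrt{a_1}+\sqrt{a_2}\ge1.39\sqrt a$. The total number of deleted vertices is therefore at most
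$$a/2+2s-22c\sqrt a=a/2-16c\sqrt a.\qquad\blacksquare$$

### 3.2 Gluing

A tuple $z$ **$d$-pins** $v$ if, within $G$, $zv\equiv_d zw$ implies $w=v$. Suppose also that $z\equiv_{d+1}z'$. By (E), there is exactly one $v'$ with $zv\equiv_d z'v'$. Call it the **partner** of $v$.

A tuple $z$ **$d$-controls** a connected set $C\subseteq V(G)$ if it $d$-pins $N(C)$ and the following holds for every $H$. Whenever $u,v\in C$ and $zuv\equiv_{d+1}z'u'v'$, some bijection $\varphi$ is exact on $C$, sends $N(C)$ to partners, and satisfies $u',v'\in\varphi(C)$.

Pinning, partners and control persist when $d$ is increased or the tuples are extended.

**Lemma 6.** Let $|z|\le k-2$, let $z$ $d$-pin a set $K$, and let $N(R)\subseteq K$. Suppose $z$ $d$-controls every component of $G[R\setminus K]$. If $z\equiv_{d+3}z'$, then some bijection is exact on $R$ and sends $K$ to partners.

*Proof.* Let $\tau$ be the partner map on $K$. By (E), it is a partial isomorphism and preserves degrees. Choose a bijection $f$ with $zu\equiv_{d+2}z'f(u)$ for all $u$.

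Let $C$ be a component of $G[R\setminus K]$ and let $u\in C$. Choose a bijection $g$ with $zuv\equiv_{d+1}z'f(u)g(v)$ for all $v$. It extends $\tau$.

By control, the component $C'$ of $H-\tau(N(C))$ containing $f(u)$ has size $|C|$ and contains $g(v)$ for every $v\in C$. Thus $C'=g(C)$, which avoids $\tau(K)$. Hence $C'$ is a component of $H-\tau(K)$. By control again, $\tau$ extends to an isomorphism $G[C\cup K]\to H[C'\cup\tau(K)]$.

So $f$ sends each vertex of $R\setminus K$ into a component with the same isomorphism type over $\tau$ as its own. Since $f$ is injective, we can match the components of $G[R\setminus K]$ injectively to components of $H-\tau(K)$ of the same type.

Combining the isomorphisms embeds $G[R\cup K]$ into $H$ and preserves degrees on $R$. Any extension to a bijection is exact on $R$. ∎

### 3.3 The induction

Set $\ell=2\gamma b+3$ and $k=\ell+2b(2\gamma+\ell)+2$. We maintain a patching, a set $X$ of patches, and a depth $d$. Each patch has a *name*, a tuple of at most $b$ vertices. Let $z_D$ be the concatenation of the names of the patches in $N(D)$. The invariants are:

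- **(I1)** The name of each patch $P$ $d$-pins $B(P)$.
- **(I2)** Inequality (1) holds for $X$ and all $D$.
- **(I3)** If $D\subseteq V(Q)\setminus X$ is connected and $|N(D)|\le\gamma$, then $z_D$ $d$-controls every component of $G[R(D)]$.

Initially the patches are single nodes named by their bags, $X=V(Q)$, and $d=0$. Here (I2) follows from goodness, and (I3) is vacuous.

**Claim.** Let $E,Y\subseteq V(Q)$ satisfy $|E\cap X|+|N(E)|\le\gamma$ and $|Y|\le\gamma$. Let $y$ be a tuple of length at most $\ell$ containing the names of all patches in $N(E)\cup Y$. If $y\equiv_{d+k+3}y'$, then some bijection is exact on $R(E)$, maps $y$ to $y'$, and sends $B(N(E)\cup Y)$ to partners.

*Proof.* Let $Y^*$ consist of $E\cap(X\cup Y)$ and, for each entry of $y$ in $R(E)$, one patch whose bags contain that entry. Then $|Y^*|+|N(E)|\le2\gamma+\ell$. Apply Lemma 5 to $E$ and $Y^*$ to get $Z$. Every component $D$ of $Q[E\setminus(Z\cup Y^*)]$ avoids $X$ and has at most $\gamma$ neighbours.

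Append the names of $Z\cup Y^*$ to $y$, obtaining a tuple $z$ of length at most $k-2$. By (E), extend $y'$ to $z'\equiv_{d+3}z$.

Let $K$ consist of $B(N(E)\cup Y\cup Z\cup Y^*)$ and the entries of $y$. The components of $G[R(E)\setminus K]$ are precisely the components of the graphs $G[R(D)]$. So (I3) and Lemma 6 apply. ∎

**One stage.** Lemma 5 with $D=V(Q)$ and $Y=X$ gives a set $X'$ with $|X'|\le|X|/2$. Every component $E$ of $Q-X'$ satisfies $|E\cap X|+|N(E)|\le\gamma$.

While (1) fails for $X'$ and some $D$ in the current patching, merge the two patches supplied by goodness. Name their union by the tuple witnessing its rigidity. This process terminates, and then (I2) holds for $X'$. Each merged patch lies in one of the sets $E$ and is rigid in that $E$.

We verify (I1) and (I3) at depth $d'=d+3k+3$. Put $d_1=d+2k+3$. The Claim is always applied to the old patching.

*(I1).* Let $P\subseteq E$ be a merged patch with name $p$. Suppose $v\in B(P)$ and $pv\equiv_{d_1}pw$. Extend $pv$ by $z_E$, use (E), and apply the Claim with $H=G$. We obtain a permutation that is exact on $R(E)$, fixes $p$, and sends $v$ to $w$. Rigidity gives $w=v$. Thus $p$ $d_1$-pins $B(P)$.

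*(I3).* Let $D$ be as in (I3) for the new patching and $X'$. It lies in one set $E$. Let $u,v$ lie in a component $C$ of $G[R(D)]$, and suppose $z_Duv\equiv_{d'+1}z'u'v'$. Extend this to
$$y=z_Duvz_E\equiv_{d_1+1}y'.$$
Apply the Claim with $Y$ the set of unmerged patches in $N(D)$. It gives a bijection $\varphi$ that is exact on $R(E)$, maps $y$ to $y'$, and sends $B(N(E)\cup Y)$ to partners.

It remains to consider a merged patch $P\in N(D)$, with name $p$, and a vertex $x\in B(P)$ with partner $x'$. We must show $\varphi(x)=x'$. Applying the Claim to $yx\equiv_{d_1}y'x'$ gives a second such bijection $\psi$, with $\psi(x)=x'$.

Let $R_1$ be the component of $G[R(E)]$ containing the set $R_0$ that witnesses rigidity of $P$. The maps $\varphi$ and $\psi$ agree on $N(R_1)$ and on an entry of $p$ in $R_1$. Hence $\varphi(R_1)=\psi(R_1)$. So $\psi^{-1}\varphi$ is exact on $R_1$ and fixes $p$. By rigidity it fixes $x$, as required.

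**Conclusion.** After at most $1+\log_2m$ stages, $X=\emptyset$ and $d=O(k\log2m)$. Apply the Claim with $E=V(Q)$ and $y$ empty. It shows that $G\equiv_{d+k+3}H$ implies $G\cong H$. This proves Proposition 3. ∎

## 4. Two topological lemmas

The *contact graph* of a family of disjoint vertex sets joins two sets when an edge runs between them.

**Lemma 7.** There is a polynomially bounded $c_0(\alpha,\rho)\ge1$ with the following property. Let $\Gamma$ be drawn in a surface of Euler genus at most $\alpha$. Let $\mathcal D$ be a family of disjoint connected vertex sets whose contact graph has treewidth at least $c_0\sqrt m$. Then there are $m$ disjoint closed discs such that:

- each contains $\rho$ disjoint nested cycles of $\Gamma[\bigcup\mathcal D]$, the outermost being its boundary;
- in each, two adjacent members of $\mathcal D$ lie strictly inside the innermost cycle;
- no member of $\mathcal D$ meets two disc boundaries.

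*Proof.* By (T2), the contact graph has a grid minor containing $m+2\alpha\rho$ square tiles of side $2\rho+2$. Choose them disjoint, pairwise nonadjacent and off the grid boundary. Each tile has $\rho$ rings around a $2\times2$ centre. Contract the branch sets, so that the grid is drawn in the surface.

Fix a ring level, and let $O$ be the connected part of the grid outside all rings of that level. By (T3), all but $\alpha$ of these rings bound discs avoiding $O$. The discs are disjoint, since every ring is adjacent to $O$.

Suppose such a disc does not contain the grid interior $I$ of its ring. Then $O$, $I$ and a new vertex in the disc form a $K_{3,3}$ minor with three ring vertices. These minors share only $O$, so by (T4) there are at most $\alpha$ of them.

Discard the at most $2\alpha\rho$ tiles that fail at some level. Undo the contractions and choose a cycle through the branch sets of each remaining ring. ∎

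We next encode vortices in a form that survives taking minors. A **sketch** of a graph $J$ is a graph $\Gamma$ drawn in a surface of Euler genus at most $\alpha$. Its vertices are of three kinds: at most $\alpha$ *hubs*, *rim* vertices each adjacent to a hub, and *ordinary* vertices.

Each $v\in V(J)$ has a nonempty connected set $\Gamma_v\subseteq V(\Gamma)$. Each $x\in V(\Gamma)$ has a *guard* $Z_x\subseteq\{v:x\in\Gamma_v\}$ of size at most $\kappa$. We require:

- **(S1)** Ordinary vertices $v$ are vertices of $J$, with $\Gamma_v=Z_v=\{v\}$. Edges of $\Gamma$ between them are edges of $J$. All other sets $\Gamma_v$ consist of rim vertices.
- **(S2)** If $uv\in E(J)$, then $\Gamma_u$ and $\Gamma_v$ intersect or are adjacent.
- **(S3)** If $x\in\Gamma_v$ but $v\notin Z_x$, then $\Gamma_v=\{x\}$, and $x\in\Gamma_u$ for every neighbour $u$ of $v$.

A sketch passes to a minor with given branch sets as follows.

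1. Delete unused ordinary vertices, and contract each entirely ordinary branch set.
2. In every other branch set, contract each component of its ordinary part onto an adjacent rim vertex lying in $\Gamma_v$ for some $v$ in that branch set. Assign to this branch set the union of the sets $\Gamma_v$ of its non-ordinary vertices.
3. Let the new guard at $x$ consist of the branch sets meeting the old guard.
4. Delete loops, parallel edges, and edges between ordinary vertices that are absent from the minor.

Properties (S1) and (S2) are immediate. For (S3), suppose a branch set contains some $v$ with $x\in\Gamma_v$ and avoids $Z_x$. By connectivity and (S3), all its vertices $u$ have $\Gamma_u=\{x\}$.

The next lemma is akin to Joret and Wood's bound on clique minors in almost-embeddable graphs.

**Lemma 8.** There is $t$, polynomial in $\alpha$, such that no graph $J$ with a sketch $\Gamma$ has the following configuration: $t$ faces of $\Gamma$ bounded by cycles of ordinary vertices, and $t$ disjoint connected subgraphs of $J$, each meeting all these cycles.

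*Proof.* Add an ordinary vertex inside each of the faces, joined to its boundary. This creates a $K_{t,t}$ minor. Its sides are the new vertices $a_1,\dots,a_t$ and the subgraphs $b_1,\dots,b_t$. Let $\Gamma'$ be the resulting sketch of this minor.

Every branch set contains an ordinary vertex, so $x\in\Gamma'_v$ implies $v\in Z_x$. The sets $\Gamma'_{a_i}\cup\Gamma'_{b_i}$ therefore form a bramble of order at least $t/\kappa$.

On the other hand, every vertex of $\Gamma'$ is within distance two of a hub or of $a_1$. If $t/\kappa-1\ge c_0(\alpha,2)\sqrt{\alpha+2}$, Lemma 7 gives a disc that avoids the hubs and $a_1$ and has a vertex strictly inside two nested cycles. This is a contradiction. ∎

## 5. Constructing the host

Put $\theta=\max(\theta_0,201\kappa)$ and $b=12\theta$.

### 5.1 The recursion

We use Robertson and Seymour's local-to-global scheme. An instance is an induced subgraph $G^\circ$ with a *root set* $S$. The root set has size less than $10\theta$ and contains every vertex of $G^\circ$ with a neighbour outside $G^\circ$.

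For each instance we build a host of $G^\circ$ with a connected *top sheet*, all of whose bags contain $S$. The top sheet of each child instance is attached to it by one edge. We start with $(G,\emptyset)$ and omit children that consist only of root vertices.

If $|V(G^\circ)|\le10\theta$, use a single node. Otherwise enlarge $S$ to size $10\theta$.

Suppose a separation $(V_1,V_2)$ of order less than $\theta$ has at least $\theta$ vertices of $S$ strictly on each side. Then use one node with bag $S\cup(V_1\cap V_2)$. Its children are the graphs $G^\circ[V_i]$, with root sets $(S\cap V_i)\cup(V_1\cap V_2)$.

Assume from now on that there is no such separation. Then deleting fewer than $\theta$ vertices leaves one **heavy** component, containing more than $8\theta$ vertices of $S$. The other components together contain fewer than $\theta$ vertices of $S$. The heavy components define a tangle of order $\theta$.

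Apply (T1) and put $G'=G^\circ-A$. In the rest of this section, neighbourhoods are taken in $G'$ unless stated otherwise. Call a set **light** if it contains fewer than $\theta$ vertices of $S$. We repeatedly use:

> A set with fewer than $\theta-\alpha$ neighbours and at most $8\theta$ vertices of $S$ is light.

### 5.2 Removing separations of order at most three

This reduction is related to Grohe's quasi-4-connected components.

Choose an inclusion-minimal set $V^*$ such that every component of $G'-V^*$ is light and has at most two neighbours. Let $J^*$ be the graph on $V^*$ in which two vertices are adjacent if a path with no inner vertex in $V^*$ joins them.

The **territory** $\widehat U$ of $U\subseteq V^*$ consists of $U$ and all components of $G'-V^*$ adjacent to it. Thus $N(\widehat U)=N_{J^*}(U)$. Minimality of $V^*$ gives:

**(R1)** If $U\ne\emptyset$ and $\widehat U$ is light, then $|N_{J^*}(U)|\ge3$.

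Call such a set $U$ a **flap** if equality holds. By (R1) and submodularity of $|N_{J^*}(\cdot)|$, the union of two intersecting flaps is a flap. So maximal flaps are disjoint.

The **classes** are the maximal flaps and the remaining singletons of $V^*$. Let $J$ be their contact graph in $J^*$.

**(R2)** The three neighbours of a maximal flap lie in different classes. Each is adjacent in $J^*$ to every component of the flap.

Indeed, if two of them lay in one class, the union of the two classes would be a flap. The second assertion follows from (R1). In particular, the union of two adjacent classes is connected in $J^*$, and two adjacent maximal flaps are each connected.

**(R3)** A light set $U\subseteq V(G')$ with at most three neighbours meets at most one class. If it has at most two neighbours, it meets none.

To see this, put $U^*=U\cap V^*$. Each $J^*$-neighbour of $U^*$ accounts for a different vertex of $N(U)$, on the path realizing the adjacency. The territory of $U^*$ lies in the union of $U$ and at most three components of $G'-V^*$, so it is light. Thus $U^*$ is empty or a flap, and in the latter case $|N(U)|=3$.

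A **pocket** is a connected light set with at most three neighbours. From (R2) and (R3) we get an intrinsic description:

**(R4)** A vertex lies in $V^*$ exactly when it lies in no pocket with at most two neighbours. Distinct vertices of $V^*$ share a class exactly when they lie in pockets with the same nonempty neighbourhood.

For a non-flap class $j$, let $\beta(j)=j$. For a maximal flap $j$, let $\beta(j)$ consist of $N_{J^*}(j)$ and the vertices of $j$ that are $J^*$-adjacent to other maximal flaps. By (R2), $|\beta(j)|\le6$. Put $W=\bigcup_j\beta(j)$. The definitions give:

**(R5)** For $v\in W$, the classes $j$ with $v\in\beta(j)$ are the class of $v$ and some of its neighbours. Each component of $G'-W$ is either a component of $G'-V^*$, or lies in the territory of a maximal flap $j$ and has all its neighbours in $\beta(j)$.

All these components are light, so $|V(J)|\ge(\theta-\alpha)/6$.

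**(R6)** $J$ is a subdivision of a 3-connected graph.

*Proof.* Let $Z$ be a cut of at most two classes. The components of $J-Z$ have disjoint territories. So all but at most one of these territories contain at most $5\theta$ vertices of $S$. Let $L\subseteq V^*$ be the union of the classes in such a component. Let $U$ consist of $L$ and the flaps of $Z$ adjacent to it.

Then $U$ has at most four $J^*$-neighbours and a light territory. By (R1) and maximality of flaps, it has exactly four. So $Z$ consists of two nonadjacent flaps $j,j'$. Each has one neighbour in $L$, say $y$ and $y'$, and their other four neighbours are distinct.

By (R1), $L\setminus\{y,y'\}$ is empty. Also $y=y'$, since otherwise $j\cup\{y\}$ would be a flap. There is no second such component, because $j,j'$ have no other common neighbour.

Thus every cut of size at most two cuts off just one vertex of degree two, whose neighbours are nonadjacent and have degree three. Suppressing these vertices gives a simple 3-connected graph. ∎

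**(R7)** If $13|Z|+\alpha<\theta$, the heavy component $K$ of $G'-Z$ contains the territory of a class.

*Proof.* At most $2|Z|$ class territories meet $Z$. Delete $Z$ and the sets $\beta(j)$ of these classes. The resulting heavy component lies in $K$ and meets some class $j$. Since it lies in no flap territory, $\widehat j$ avoids $Z$.

If $\widehat j$ is connected, we are done. Otherwise $j$ is a flap, and $K$ contains a neighbour of $\widehat j$. Then (R2) gives $\widehat j\subseteq K$. ∎

### 5.3 A sketch of $J$

Choose one $J^*$-component of each class and realize its edges by paths. By (R2), this exhibits $J$ as a minor of $G'$. The branch set of each class $j$ meets $j$ and lies in $\widehat j$.

By (R3), at most one branch set lies wholly in any cell interior. We may therefore replace each cell by a clique on $\Omega_i$ and one new vertex, drawn in the cell's disc. The resulting graph still has $J$ as a minor, with branch sets unchanged outside cell interiors.

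This graph has a sketch. Replace each vortex by a path through $\Omega_i$ and a hub adjacent to $\Omega_i$. For a vortex vertex $v$, set $\Gamma_v=\{\omega:v\in V_\omega\}$, and use the guards $Z_\omega^\circ$.

Passing to the minor gives a sketch $\Gamma$ of $J$. Since $J$ is connected, we can discard unused components and assume $\Gamma$ is connected.

### 5.4 The sheet

Let $\Lambda$ be $\Gamma$ with every edge subdivided. Give the new node on $xy$ the guard $Z_x\cup Z_y$. Let $\Lambda_j$ consist of $\Gamma_j$ and the new nodes whose guards contain $j$. These sets are connected and still satisfy (S3). By (S2) and (S3), they intersect for adjacent classes.

For $v\in W$, put
$$\Lambda(v)=\bigcup_{j:\,v\in\beta(j)}\Lambda_j.$$
For each component $U$ of $G'-W$, choose one node $x$ and put $\Lambda(v)=\{x\}$ for all $v\in U$. If $U$ meets a class $j$, choose $x\in\Lambda_j$. Otherwise choose $x$ in the sets $\Lambda_j$ of the at most two classes adjacent to $U$.

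By (R5), each $\Lambda(v)$ is connected, and these sets intersect for adjacent vertices. Define
$$Y_x=\bigcup_{j\in Z_x}\beta(j),\qquad I_x=\{v:x\in\Lambda(v)\}\setminus Y_x.$$
Then $|Y_x|\le12\kappa$. By (S3) and (R5), every $v\in I_x$ has $\Lambda(v)=\{x\}$. Hence $N(I_x)\subseteq Y_x$.

*The set $I_x$ is light.* Let $Z$ consist of $Y_x$, one vertex from each class in $Z_x$, and also $Z_x^\circ$ if $x$ is a rim vertex. Then $|Z|\le15\kappa$. By (R7), some territory $\widehat j$ lies in the heavy component of $G'-Z$.

Clearly $j\notin Z_x$. If $x\in\Lambda_j$, then $x$ would be a rim vertex and the branch set of $j$ would meet $V_x\setminus Z_x^\circ$. That is impossible, since this set is light and its neighbours lie in $Z$.

So $x\notin\Lambda_j$. For $v\in j$, the set $\Lambda(v)$ meets $\Lambda_j$, and hence $v\notin I_x$. Thus $I_x$ does not contain the heavy component of $G'-Y_x$, and it is light.

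Take $\Lambda$ as the top sheet, with bags
$$B_x=Y_x\cup A\cup S.$$
At each node $x$, attach the child $G^\circ[I_x\cup Y_x\cup A]$. Its root set is $Y_x\cup A\cup(S\cap I_x)$, of size less than $10\theta$.

This completes the host. Its bags have size at most $b$. Each instance uses up a non-root vertex, and siblings have disjoint sets of non-root vertices. So there are at most $n$ sheets, each with $O(n^2)$ nodes.

## 6. The host is good

Suppose $Q,X,D$ violate (1). Put
$$\mu=|D\cap X|+|N(D)|,\qquad \rho=t+15,\qquad c=\left\lceil c_0(\alpha,\rho+4)\sqrt{\alpha+20\theta+1}\,\right\rceil.$$

### Step 1: Choosing a disc

Edges between sheets are bridges. So the treewidth of $Q[N[D]]$ is attained within one sheet $\Lambda$, and we use the notation of Section 5 for that sheet.

Apply Lemma 7 to the patches of $N[D]$ in $\Lambda$. It gives $\mu+\alpha+20\theta+1$ discs, each with $\rho+4$ nested cycles. Associate with each disc its nodes and all descendant sheets hanging from them. This node set is connected.

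No patch meets two of these sets. For a patch in $\Lambda$ that did so would meet two disc boundaries, and a descendant sheet hangs from only one node. Moreover, at most $20\theta$ classes have territories meeting $S$.

We can therefore choose a disc containing no hub and no ordinary class whose territory meets $S$, and whose associated set $D_0$ avoids every patch of $(D\cap X)\cup N(D)$. Since $D_0$ is connected and meets a patch of $N[D]$, it lies in the union of $D\setminus X$.

Regard the nested cycles as cycles $C_0,\dots,C_{\rho+3}$ of $\Gamma$, numbered outwards. Let $P$ be the union of the two adjacent patches inside $C_0$. We show that $P$ is rigid in $D_0$.

All vertices of $\Gamma$ strictly inside $C_{\rho+3}$ are ordinary. For $i\le\rho+2$, let $K_i$ be the subgraph of $J$ drawn on or inside $C_i$. Let $T_i$ be the union of the territories of its classes. Then:

- $T_\rho$ is connected by (R2), and it avoids $S$.
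- $T_\rho\subseteq R(D_0)$, since $\Lambda(v)$ lies within $C_{\rho+2}$ for $v\in T_\rho$.
- For $i<\rho$, we have $N_{G'}(T_i)\subseteq T_{i+1}$.
- For $i<\rho$, every pocket meeting $T_i$ lies in $T_{i+1}$, by (R3).

For $i\in\{\rho-6,\rho-4,\rho-2,\rho\}$, let $L_i$ be the union of the territories of the classes on $C_i$. These four sets are connected and disjoint. Every path in $G'$ from $T_{\rho-8}$ to the outside of $T_\rho$ meets all four.

Choose a face boundary $F_0$ inside $C_1$, an edge $a_1a_2$ of $F_0$, and a vertex $a_3$ of $F_0$ not on the other face at that edge. Such a vertex exists because both boundaries are induced cycles, as shown in Step 3.

Let $p$ list $S\cup A$, one vertex from each of the classes $a_1,a_2,a_3$, and two vertices of $V^*$ from different classes in each $L_i$. Then $|p|\le b$. Take $R_0=T_\rho$, and let $\varphi$ be a permutation of $V(G)$ that is exact on $T_\rho$ and fixes $p$.

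### Step 2: The permutation acts locally on $J$

The set $\varphi(T_\rho)$ is connected, meets $T_\rho$, and avoids $S\cup A$. It therefore lies in $G'$, and $\varphi$ preserves $G'$-neighbourhoods on $T_\rho$.

Every pocket $U$ meeting $\varphi(T_{\rho-8})$ lies in $\varphi(T_\rho)$. Otherwise, pull back a path in $U$ up to its first exit from $\varphi(T_\rho)$. This shows that $U$ meets all four sets $\varphi(L_i)$. One of them avoids $N_{G'}(U)$ and so lies in $U$. It contains fixed vertices from two classes, contradicting (R3).

All subsets of $T_\rho$ and of $\varphi(T_\rho)$ are light. Hence $\varphi$ maps the pockets meeting $T_{\rho-8}$ bijectively to those meeting $\varphi(T_{\rho-8})$, preserving neighbourhoods.

By (R4), $\varphi$ preserves membership and non-membership in $V^*$ on $T_{\rho-8}$. It consequently preserves $J^*$-neighbourhoods on $V^*\cap T_{\rho-9}$.

Now let $v\in T_{\rho-12}$. Any pocket containing $v$ lies in $T_{\rho-11}$, and any pocket with the same nonempty neighbourhood lies in $T_{\rho-8}$. By exactness and the pocket correspondence, the analogous statement holds for $\varphi(v)$. So (R4) shows that $\varphi$ maps each class of $K_{\rho-12}$ onto a class.

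Put $r=\rho-13=t+2$. The induced map on classes, also written $\varphi$, is injective and satisfies
$$N_J(\varphi(j))=\varphi(N_J(j))\qquad\text{for all }j\in V(K_r).$$

### Step 3: Faces map to faces

Call a plane subgraph $K\subseteq J$ *open* if its outer boundary is a cycle $C$ and it contains every edge of $J$ incident with $K-C$. Both $K_r$ and $K':=\varphi(K_r)$, with the transported drawing, are open.

**(F)** In an open subgraph, a cycle disjoint from the outer cycle bounds a face if and only if it is induced and non-separating in $J$.

To prove (F), add to $K$ an outer vertex adjacent to all of $C$. By (R6) and Menger's theorem, each inner vertex of degree at least three has a 3-fan to $C$. So the resulting plane graph is a subdivision of a 3-connected graph. The rest of $J$ attaches only to $C$. Hence a cycle avoiding $C$ is induced and non-separating in this plane graph exactly when it is so in $J$. Now apply (T5).

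**Claim.** Let $F$ bound a face inside $C_1$. If $\varphi(F)$ meets $K_1$, then $\varphi(F)$ bounds a face of $K_r$.

*Proof.* By (F) applied to $K'$, the cycle $\varphi(F)$ is induced and non-separating in $J$. If it avoids $C_r$, it lies in $K_r$, and (F) finishes the proof.

Suppose it meets $C_r$. For each $i=1,\dots,t$, it then has an edge $e_i$ whose interior lies strictly between $C_i$ and $C_{i+1}$. The two face boundaries of $K_r$ containing $e_i$ lie in that closed annulus. They avoid $C_r$, so they differ from $\varphi(F)$ and are induced and non-separating in $J$.

If both also avoided $\varphi(C_r)$, then both would bound faces of $K'$, by (F). Together with $\varphi(F)$, this would give three faces of $K'$ at $e_i$, which is impossible.

So one of them, say $F_i$, meets $\varphi(C_r)$. It also contains $e_i$, which lies in $\varphi(K_1)$. Therefore $F_i$ meets every one of $\varphi(C_1),\dots,\varphi(C_t)$.

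The cycles $F_1,\dots,F_t$ bound distinct faces of $\Gamma$, and the cycles $\varphi(C_1),\dots,\varphi(C_t)$ are disjoint. This contradicts Lemma 8. ∎

### Step 4: The centre is fixed

By the Claim, $\varphi(F_0)$ is a face boundary containing $a_1a_2$ and $a_3$. It therefore equals $F_0$. Since $\varphi$ fixes both ends of an edge of this cycle, it fixes the whole cycle pointwise.

Suppose one face boundary inside $C_1$ is fixed pointwise, and another shares an edge with it. By the Claim and injectivity, the second is mapped to itself, and so is also fixed pointwise. The faces inside $C_1$ are connected through shared edges. Hence $\varphi$ fixes every class of $K_1$ as a set.

Let $j$ be a class of $K_0$. If $j$ is not a flap, its single vertex is fixed. If it is a flap, then by (R2) each vertex of $\beta(j)$ is the unique element of $N_{J^*}(j)\cap j'$ or of $N_{J^*}(j')\cap j$, for some adjacent class $j'$. Such a class lies in $K_1$, so these vertices are fixed too.

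Finally,
$$B(P)\subseteq S\cup A\cup\bigcup_{j\in V(K_0)}\beta(j).$$
Thus $\varphi$ fixes $B(P)$ pointwise, and $P$ is rigid in $D_0$. This proves Proposition 4.

The constants $b$ and $c$ are polynomial in $\alpha$ and $\theta_0$, and the host has $O(n^3)$ nodes. Proposition 3 now gives Theorem 1, and hence Corollary 2. ∎
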